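\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\co}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\sC}{\mathcal C}
\newcommand{\gA}{\mathfrak A}
\newcommand{\gB}{\mathfrak B}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gc}{\mathfrak c}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\gr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tf}{T_{\rm f}}
\DeclareMathOperator{\st}{St}
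\DeclareMathOperator{\cl}{Cl}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Cubic algebras beyond Landau's exponent]
{Distributions of discriminants of cubic algebras beyond Landau's exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field of degree $n\ge2$. We count the cubic orders and
the cubic extensions of $k$ by discriminant, with a given Steinitz class and
finitely many splitting conditions. The error term is $O(X^{1-\delta_n+\eps})$,
where $\delta_n=\max\{3/(4n+4),n^{-2/3}/10\}$. In particular the second term,
of order $X^{5/6}$, is established over all quadratic and cubic base fields.
For counts with a smooth weight it is established for every $n$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

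Throughout, $k$ is a number field of degree $n\ge2$ with ring of integers
$\co$, class group $\cl(k)$ and class number $h_k$. A \emph{cubic algebra} is
an $\co$-algebra $R$ which is projective of rank $3$. We write $N(\Delta_R)$
for the norm of its relative discriminant and $\st(R)\in\cl(k)$ for its
Steinitz class. Fix a finite set $T$ of places and a family
$L_T=(L_v)_{v\in T}$, where $L_v$ is a separable cubic algebra over $k_v$.
Let $\sC(L_T)$ be the set of isomorphism classes of $R$ such that $R\otimes k$
is a field and $R\otimes k_v\cong L_v$ for $v\in T$. The maximal orders form a
subset $\sC(L_T)^{\max}$, which we identify with a set of cubic extensions of
$k$. For $\ga\in\cl(k)$ put
\[
h_{L_T}(\ga,X)=\#\{R\in\sC(L_T)\mid \st(R)=\ga,\ N(\Delta_R)<X\},
\]
and define $h^{\max}_{L_T}(\ga,X)$ in the same way from $\sC(L_T)^{\max}$. Let
\[
\delta_n=\max\Bigl\{\frac3{4n+4},\ \frac1{10\,n^{2/3}}\Bigr\}.
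\]
Our main result is the following.

\begin{thm}\label{thm:main}
For every $L_T$, every $\ga\in\cl(k)$ and every $\eps>0$,
\begin{align*}
h_{L_T}(\ga,X)&=\frac{\gA_{L_T}}{h_k}X+\frac65\,\gB_{L_T}(\ga)X^{5/6}
 +O(X^{1-\delta_n+\eps}),\\
h^{\max}_{L_T}(\ga,X)&=\frac{\gA^{\max}_{L_T}}{h_k}X
 +\frac65\,\gB^{\max}_{L_T}(\ga)X^{5/6}+O(X^{1-\delta_n+\eps}),
\end{align*}
with the constants given in Theorem \ref{thm:const}.
\end{thm}

Taniguchi \cite[Theorem 1.1]{Ta2} obtained the error exponent $(5n-1)/(5n+1)$
for the sum of $h_{L_T}(\ga,X)$ over $\ga$. For a single class he needed some
$L_v$ to be a field. In that case he reached $(4n-1)/(4n+1)$, the exponent
which Landau's method extracts from the functional equation. The exponents
compare as follows.
\[
\begin{array}{c|cccc}
n&2&3&4&n\to\infty\\ \hline
\text{\cite[Theorem 1.1]{Ta2}}&9/11&7/8&19/21&1-(2/5+o(1))n^{-1}\\
\text{Landau's exponent}&7/9&11/13&15/17&1-(1/2+o(1))n^{-1}\\
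\text{Theorem \ref{thm:main}}&3/4&13/16&17/20&1-n^{-2/3}/10
\end{array}
\]
Since $13/16<5/6<11/13$, the second term now exceeds the error for cubic base
fields, where Landau's method cannot detect it.

Next we describe the constants. We may assume that $T$ contains all infinite
places, since the general case follows by summation. Let $\Tf$ be the set of
finite places in $T$, let $\Delta_k$ be the absolute value of the discriminant
of $k$, and let $\gc_k$ be the residue of $\zeta_k(s)$ at $1$. Put
$\theta_v=\#\aut(L_v)$. For $v$ infinite we set $\alpha_v=\theta_v^{-1}$ and
\[
\beta_v=\frac{\sqrt3\,\Gamma(1/3)^3}{4\pi},\quad
\frac{3\,\Gamma(1/3)^3}{4\pi},\quad
\frac{\sqrt3\,\Gamma(1/3)^6}{8\pi^2}
\qquad\text{for } L_v=\R^3,\ \R\times\C,\ \C^3.
\]
Let $\omega$ be a character of $\cl(k)$ with $\omega^3=1$. For a finite place
$v$, with prime $\gp_v$ of norm $q_v$, put
$\eta_v=\bar\omega(\gp_v)q_v^{-1/3}$. For $v\in\Tf$, let $\Delta_v$ be the norm
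of the discriminant of $L_v$ and let $f_i$ be the residue degrees of its
factors. Define
\begin{gather*}
E_v(u)=\prod_i(1+u^{f_i}),\qquad
\Omega_v(u)=\frac{E_v(u)}{(1-u^2)(1-q_vu^3)},\\
\alpha_v=\frac{(1-q_v^{-1})(1-q_v^{-2})}{\theta_v\Delta_v},\qquad
\beta_v=\frac{(1-q_v^{-1})(1-\eta_v)E_v(\eta_v)}{\theta_v\Delta_v},\\
\gA_0=\frac{\gc_k\zeta_k(2)}2\prod_{v\in T}\alpha_v,\qquad
\gB_0(\omega)=\frac{\gc_kL(1/3,\bar\omega)}{6\Delta_k^{1/2}}\prod_{v\in T}\beta_v.
\end{gather*}

\begin{thm}\label{thm:const}
If $T$ contains all infinite places, then
\begin{align*}
\gA_{L_T}&=\gA_0\prod_{v\in\Tf}\Omega_v(q_v^{-2}),\qquad
\gA^{\max}_{L_T}=\gA_0\prod_{v\notin T}(1-q_v^{-2})(1-q_v^{-3}),\\
\gB_{L_T}(\ga)&=\frac1{h_k}\sum_{\omega^3=1}\bar\omega(\ga)\gB_0(\omega)
 \prod_{v\in\Tf}\Omega_v(\eta_v^5),\\
\gB^{\max}_{L_T}(\ga)&=\frac1{h_k}\sum_{\omega^3=1}\bar\omega(\ga)\gB_0(\omega)
 \prod_{v\notin T}(1-q_v^{-2})(1-\eta_v^5).
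\end{align*}
\end{thm}

\begin{rem}
For $3\nmid h_k$, or after summation over $\ga$, the constants for orders are
those of \cite[Theorem 5.5 and Table 1]{Ta2}. For $3\mid h_k$ our formula
corrects the second coefficient in \cite[Theorem 1.3]{Ta2}, where every cubic
character is given the weight of the trivial one. The residue at $s=5/6$ in
\cite[Theorem 5.2]{Ta2} has to be twisted by $\omega$. Indeed, replacing the
test function $\Phi(x)$ by $\Phi(zx)$ multiplies the zeta integral by
$\omega(z)^{-2}|z|_\A^{-4s}$. Similar twisted $L$-values occur over $\Q$ in
\cite{TT2}. We compute the second term directly in Section \ref{sec:zeta}.
\end{rem}

One expects the second term to exceed the error for all $n$. For $n\ge4$ we
have not been able to prove this with a sharp cutoff. We do prove it with a
smooth one. Write $\widetilde W(s)=\int_0^\infty W(u)u^{s-1}du$.

\begin{thm}\label{thm:smooth}
For every $n\ge2$ and $W\in C_c^\infty(\R_{>0})$,
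\[
\sum_{\substack{R\in\sC(L_T)\\ \st(R)=\ga}}W\Bigl(\frac{N(\Delta_R)}X\Bigr)
=\frac{\gA_{L_T}}{h_k}\widetilde W(1)X+\gB_{L_T}(\ga)\widetilde W(5/6)X^{5/6}
+O(X^{3/4+\eps}).
\]
The same holds for $\sC(L_T)^{\max}$ with $\gA^{\max}_{L_T}$ and
$\gB^{\max}_{L_T}(\ga)$.
\end{thm}

The second term for cubic orders was found by Shintani \cite{Sh} over $\Q$ and
by Taniguchi \cite{Ta1,Ta2} over quadratic fields. For cubic extensions of a
number field the main term is due to Datskovsky and Wright \cite{DW2}, and the
equidistribution of Steinitz classes to Kable and Wright \cite{KW}. The second
term for cubic fields was conjectured in \cite{DW2,Ro}. Over $\Q$ it was proved
in \cite{BST,TT1}, and the error was reduced in \cite{BTT,Ah}. We know of no
earlier proof over another number field. Our method gives nothing new for
$k=\Q$.

To pass Landau's exponent we estimate exponential sums over binary cubic forms.
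Hough and Lee \cite{HL} did this over $\Q$ by van der Corput's method, obtaining
a small power saving. We need a saving of Weyl's strength. We cut the sum into
quadratic sums in four variables over $\co$, and use the homogeneity of the
discriminant to average these over the scalars in $k\otimes\R$. In four
variables such an average exhibits square-root cancellation. Averages of this
kind come from G\"otze \cite{Go} and \cite{BGHM}, building on \cite{EMM}, and
Blomer \cite{Bl} applied them to Epstein zeta functions. For large $n$ we use
instead Wooley's form of Vinogradov's mean value theorem \cite{Wo}, in the
manner of \cite{HB}. The slicing in the cusp and the sieve for maximal orders
are adapted from \cite{BST}.

Section \ref{sec:notation} fixes notation, and Section \ref{sec:forms} collects
the algebraic facts. The averaging estimate is proved in Section
\ref{sec:theta} and applied to lattice sums in Section \ref{sec:sums}. In
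Section \ref{sec:zeta} we compute the two main terms. The theorems above are
deduced in Section \ref{sec:density}.

\section{Notation and reduction theory}\label{sec:notation}

From now on $T$ contains the infinite places. Implied constants may depend on
$k$, $L_T$, $\eps$ and fixed test functions. A quantity is \emph{negligible} if
it is $O(X^{-C})$ for every $C$. We put $e(u)=e^{2\pi iu}$. For a character
$\omega$, $\delta(\omega)$ is $1$ if $\omega$ is trivial and $0$ otherwise.

Let $k_\infty=k\otimes\R$ and $\tr=\tr_{k_\infty/\R}$, and let $\mathfrak d$ be
the different. For $x,\xi\in k_\infty^d$ we put
$\langle x,\xi\rangle=\tr\sum x_i\xi_i$. The largest ordinary absolute value of
a component of $x$ is denoted by $|x|$, and
$|a|_\infty=|N_{k_\infty/\R}(a)|$ for $a\in k_\infty$.

Two elementary facts will be used freely.
\begin{enumerate}[(i)]
\item A ball of radius $\rho$ in $k_\infty$ contains
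$O(1+\rho^n/N\mathfrak b)$ points of any coset of a fractional ideal
$\mathfrak b$. If it is centred at $0$, it contains $O(\rho^n/N\mathfrak b)$
nonzero points of $\mathfrak b$.
\item Translating a symmetric convex body, or dilating it by a bounded factor,
increases the number of lattice points in it by at most a bounded factor.
\end{enumerate}

Let $G={\rm GL}_2$, let $B$ be the lower triangular subgroup, and let
$\mathcal K\subset G(\A)$ be the standard maximal compact subgroup. Measures are
normalized as in \cite[Section 2]{Ta2}. Thus $\A/k$ has volume $\Delta_k^{1/2}$,
the group $\A^1/k^\times$ has volume $\Delta_k^{1/2}\gc_k$, and
\[
dg=|t_2/t_1|_\A\,d\kappa\,d^\times t_1\,d^\times t_2\,du
\quad\text{for}\quad
g=\kappa\diag(t_1,t_2)\begin{pmatrix}1&0\\u&1\end{pmatrix}.
\]
On $G(\A)^1=\{|\det g|_\A=1\}$ and on $G(k_\infty)^1$ we use the measure $d^1g$
with $dg=d^1g\,d^\times|\det g|$. Characters of $\cl(k)$ are regarded as idele
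class characters.

For $g\in G(\A)^1$ put $\hgt(g)=|t_1|_\A$. For $y>0$ put
$a(y)=\diag(y,y^{-1})\in G(k_\infty)$. Fix a smooth $\chi:\R_{>0}\to[0,1]$ equal
to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$, and let
$\chi^*(g)=\sum_{\gamma\in G(k)/B(k)}\chi(\hgt(g\gamma))$. By reduction theory
this sum has at most one nonzero term, and there is a compact set
$\mathfrak S\subset G(\A)^1$ with the following properties.
\begin{enumerate}[(a)]
\item The support of $1-\chi^*$ lies in $\mathfrak S\,G(k)$.
\item If $\hgt(g)=y^n\ge1$, then $g\in\mathfrak S\,a(y)B(k)$.
\end{enumerate}
The part of $G(\A)^1/B(k)$ where $y^n\le\hgt(g)\le2y^n$ has measure $O(y^{-2n})$.

\section{The space of binary cubic forms and local weights}\label{sec:forms}

Let $V$ be the space of forms
$x(r)=x_0r_1^3+x_1r_1^2r_2+x_2r_1r_2^2+x_3r_2^3$, with the action
$(gx)(r)=(\det g)^{-1}x(rg)$. In particular
$a(y)x=(y^3x_0,yx_1,y^{-1}x_2,y^{-3}x_3)$. Let $P$ be the discriminant, so that
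$P(gx)=(\det g)^2P(x)$, and let $V^{\rm ss}=\{P\ne0\}$.

A cubic algebra $R$ over $\co$ or $\co_v$ is determined by the form
$x_R(\xi)=\xi\wedge\xi^2$ on its quotient by the base ring. This correspondence
preserves discriminants and automorphism groups \cite[Proposition 3.1]{Ta2}.
We write $V_{L_v}$ for the $G(k_v)$-orbit belonging to $L_v$. For $v$ finite,
$x_{L_v}$ is the form of the maximal order of $L_v$.

For $x\in V(\co_v)$ let $\nu_v(x)$ be the number of zeros of $x$ in
$\mathbb P^1(\co/\gp_v)$. We extend $\nu_v$ by zero to $V(k_v)$ and write
$\nu_v(R)=\nu_v(x_R)$. The first formula below is \cite[Theorem 3.1]{DW1}, in the
form \cite[Lemma 5.7]{Ta2}. The second is a local version of the sieve identity
of \cite{BST}.

\begin{lem}\label{lem:sieve}
Let $v$ be finite and let $L_v$ be any separable cubic algebra over $k_v$. Let
$R$ run over its orders, and let $i(R)$ be the colength of $R$ in the maximal
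order. Then
\[
\sum_Ru^{i(R)}=\Omega_v(u),\qquad
\sum_Ru^{i(R)}\bigl(1-u^2-(u-u^2)\nu_v(R)\bigr)=1.
\]
\end{lem}

\begin{proof}
Let $\pi$ be a uniformizer. We count the pairs of orders $R'\subset R$ of
colength one in two ways. For given $R$ there are $\nu_v(R)$ of them. Now fix a
non-maximal $R'$.

If $\pi\mid x_{R'}$, then $R'=\co_v+\pi R''$ for an order $R''$. The possible
$R$ are then the $\nu_v(R'')$ suborders of colength one in $R''$.

Otherwise, in suitable bases, $x_{R'}=\diag(\pi^i,\pi^j)x_{L_v}$ with $i>j\ge0$.
Its first two coefficients are divisible by $\pi^2$ and $\pi$. Hence
$\diag(\pi^{-1},1)x_{R'}$ is integral and defines an order $R$. This $R$ is
unique, because each $R$ is determined by a multiple zero of $x_{R'}$ modulo $\pi$.

With $Y=\sum\nu_v(R)u^{i(R)}$ we obtain
$uY=u^2Y+(\Omega_v-1-u^2\Omega_v)$, as required.
\end{proof}

The same divisibility criterion shows that $x_{L_v}(r)$ has valuation exactly
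one whenever the primitive vector $r$ reduces to a multiple zero.

Writing the condition $x(r)\equiv0$ by means of additive characters gives the
Fourier transform of $\nu_v$.

\begin{lem}\label{lem:nu}
Let $\gp_v\nmid\mathfrak d$. Then $\widehat\nu_v(\xi)=1+q_v^{-1}$ for
$\xi\in\co_v^4$. For $\xi\notin\co_v^4$ we have $\widehat\nu_v(\xi)=q_v^{-1}$ if
\[
\xi\equiv j\,(r_1^3,\,r_1^2r_2,\,r_1r_2^2,\,r_2^3)\pmod{\co_v^4}
\]
for some $j\in\gp_v^{-1}$ and some primitive $r$, and $\widehat\nu_v(\xi)=0$
otherwise.
\end{lem}

We turn to the infinite places. Let
$A(x)=(\partial_i\partial_j\log P(x))_{0\le i,j\le3}$, and let $D(x)$ be the
determinant of its block with $i,j\in\{2,3\}$. The real Hessian of
$\log|P|_\infty$ at $x$ is the form $h\mapsto\langle A(x)h,h\rangle$, and
\begin{equation}\label{eq:hom}
A(\rho x)=\rho^{-2}A(x)\qquad(\rho\in k_\infty^\times).
\end{equation}

\begin{lem}\label{lem:hess}
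Over $\R$ or $\C$ the following hold on $V^{\rm ss}$.
\begin{enumerate}[\rm(1)]
\item $A(x)$ is invertible.
\item $(\partial_2P,\partial_3P)\ne(0,0)$.
\item $D$ vanishes only to first order. Hence $|D|_\infty^{-1/2}$ is locally
integrable on $V^{\rm ss}(k_\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
Near $(1,0,0,1)$, $\log P$ equals $2\log x_0+2\log x_3-\frac23x_1x_2$ up to a
constant and terms of order three. Since $V^{\rm ss}(\C)$ is one orbit, (1)
follows.

Put $I=x_1^2-3x_0x_2$ and $J=2x_1^3-9x_0x_1x_2+27x_0^2x_3$. Then
$27x_0^2P=4I^3-J^2$ and $\partial_3P=-2J$. For fixed $x_0\ne0$ and $x_1$, the
pair $(I,J)$ is an affine function of $(x_2,x_3)$ with Jacobian $-81x_0^3$.
Computing the Hessian of $\log(4I^3-J^2)$ in $(I,J)$, we find
\[
D=16\,I\,(2I^3-J^2)/P^3 .
\]
If $x_0=0$, then $x_1\ne0$, so $J\ne0$ and $D=-32x_1^8/P^3\ne0$. If $x_0\ne0$,
then $(I,J)\ne(0,0)$, and (2) and (3) are clear in the coordinates $(I,J)$.
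\end{proof}

\section{Averages of theta sums}\label{sec:theta}

Let $d\in\{2,4\}$. An \emph{$\co$-lattice} is a full lattice which is also an
$\co$-module. For an $\co$-lattice $\Lambda\subset k_\infty^d\times k_\infty^d$
put $\cN(\Lambda)=\#\{z\in\Lambda\mid |z|\le1\}$. For $r>0$ and
$\sigma\in k_\infty$ put
\[
g_{r,\sigma}(x,x')=\bigl(x/r,\ r(x'+\sigma x)\bigr),\qquad\text{so that}\quad
g_{r',\sigma'}\,g_{r,\sigma}=g_{rr',\,\sigma+\sigma'/r^2}.
\]
The next proposition is a number field version of the estimates in
\cite{Go,BGHM}, at the critical exponent.

\begin{prop}\label{prop:average}
Uniformly in $\Lambda$ and $r\ge1$,
\[
\int_{|\sigma|\le1}\cN(g_{r,\sigma}\Lambda)^{2/d}\,d\sigma
\ll r^\eps\,\cN(\Lambda)^{2/d}.
\]
\end{prop}

\begin{proof}
Let $\Lambda'$ run over the saturated $\co$-submodules of $\Lambda$. Let
$\cov(\Lambda')$ be the covolume of $\Lambda'$ in its real span, with $\cov(0)=1$.
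We have
\begin{equation}\label{eq:Ncov}
\cN(\Lambda)\asymp\max_{\Lambda'}\cov(\Lambda')^{-1}.
\end{equation}
The lower bound is Minkowski's. For the upper bound, choose successively shortest
$k$-independent vectors $z_1,\dots,z_i$ among those with $|z|\le1$. Then
$\cN(\Lambda)\ll\prod|z_j|^{-n}$ and $\cov(\sum\co z_j)\ll\prod|z_j|^n$.

We claim that, with $C_0$ depending only on $k$,
\begin{equation}\label{eq:onestep}
\int_{|\sigma|\le1}\cov(g_{r,\sigma}\Lambda')^{-2/d}\,d\sigma
\le C_0\cov(\Lambda')^{-2/d}\qquad(r\ge1).
\end{equation}
Let $\mathbf w$ be the exterior product of a $k$-basis of $k\Lambda'$, and let
$n_v=[k_v:\R]$. An element $g\in{\rm SL}_2(k_\infty)$ multiplies the covolume by
$\prod_v(\|g_v\mathbf w_v\|/\|\mathbf w_v\|)^{n_v}$. So we may work at one place.

The representation $\bigwedge^i(\C^2\otimes\C^d)$ of ${\rm SL}_2$ is a sum of
spaces ${\rm Sym}^j\C^2$ with $j\le d$. Take the largest component of
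$\mathbf w_v$ and factor it as a scalar times $\ell_1\cdots\ell_j$, with unit
vectors $\ell_1,\dots,\ell_j\in\C^2$. The norm of such a product is comparable to
the product of the norms. By H\"older's inequality it therefore suffices to show
\[
\int_{\sigma\in k_v,\ |\sigma|\le1}\|g_{r,\sigma}\ell\|^{-2n_v}d\sigma\ll1
\]
for a unit vector $\ell=(p,p')$. If $|p|\le1/3$, the integrand is bounded.
Otherwise the integral is
$\ll\int_{k_v}(r^{-2}+r^2|\sigma|^2)^{-n_v}d\sigma\ll1$. This proves
\eqref{eq:onestep}.

Fix $K\ge2$. The maps $g_{K,\sigma}$ with $|\sigma|\le1$ change covolumes by a
factor at most $C_K$. Choose $0<\lambda<C_K^{-2}$ and put
\[
\phi(\Lambda')=\lambda^{i(2d-i)}\cov(\Lambda')^{-1}\quad
(i=\operatorname{rank}_\co\Lambda'),\qquad
\phi^*(\Lambda)=\max_{\Lambda'}\phi(\Lambda').
\]
The maximum defining $\phi^*(g_{K,\sigma}\Lambda)$ is attained at the image of
some $\Lambda'$ with $\phi(\Lambda')\ge C_K^{-2}\phi^*(\Lambda)$. There is at most
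one such $\Lambda'$ in each rank. Indeed, if $\Lambda'\ne\Lambda''$ were two, the
inequality
$\cov(\Lambda'\cap\Lambda'')\cov(\Lambda'+\Lambda'')\le\cov(\Lambda')\cov(\Lambda'')$
would give $\phi^*(\Lambda)^2\ge\lambda^{-2}C_K^{-4}\phi^*(\Lambda)^2$. Hence
\eqref{eq:onestep} yields
\[
\int_{|\sigma|\le1}\phi^*(g_{K,\sigma}\Lambda)^{2/d}d\sigma
\le C_1\phi^*(\Lambda)^{2/d},\qquad C_1=(2d+1)C_0 .
\]

We iterate this $j$ times. The product of the $j$ maps is $g_{K^j,\sigma}$ with
$\sigma=\sigma_0+\sigma_1K^{-2}+\cdots$. For fixed $\sigma_1,\sigma_2,\dots$ this
$\sigma$ covers the ball $|\sigma|\le1/2$. By \eqref{eq:Ncov}, the integral of
$\cN(g_{K^j,\sigma}\Lambda)^{2/d}$ over that ball is
$\ll_KC_2^j\,\cN(\Lambda)^{2/d}$, with $C_2$ independent of $K$. Now take $K$ with
$C_2\le K^\eps$ and $j$ with $K^j\le r<K^{j+1}$, and cover the unit ball by $O(1)$
translates of the smaller one.
\end{proof}

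Fix $C\ge2$, and let $\cD$ be the set of $\sigma\in k_\infty$ all of whose
components have absolute value in $[C^{-1},C]$.

\begin{lem}\label{lem:descent}
Let $\Lambda_1,\Lambda_2\subset k_\infty^d$ be $\co$-lattices, let
$A\in{\rm GL}_d(k_\infty)$, and put
\[
n_r(\sigma)=\#\{(h,\xi)\in\Lambda_1\times\Lambda_2\mid
|Ah|\le r,\ |\sigma Ah-\xi|\le1/r\}.
\]
For $r\ge r_0\ge\tau^{-1/2}$ we have, uniformly in $\Lambda_1,\Lambda_2,A,\tau$,
\[
\int_{\tau\cD}n_r(\sigma)^{2/d}d\sigma\ll(r/r_0)^\eps
\int_{\tau\cD}n_{r_0}(\sigma)^{2/d}d\sigma .
\]
\end{lem}

\begin{proof}
With $\Lambda=A\Lambda_1\times\Lambda_2$ we have
$n_r(\sigma_0+\sigma/r_0^2)=\cN(g_{r/r_0,\sigma}\,g_{r_0,\sigma_0}\Lambda)$. Apply
Proposition \ref{prop:average} and integrate over $\sigma_0\in\tau\cD$. Since
$r_0^{-2}\le\tau$, a positive proportion of each ball of radius $r_0^{-2}$ centred
in $\tau\cD$ lies in $\tau\cD$. The lemma follows.
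\end{proof}

Fix a fractional ideal $\gm$. For $y\ge1$ let
$\Lambda_y=a(y)\gm^4\subset V(k_\infty)$, and let
$\Lambda_y^*=a(y)^{-1}(\gm^{-1}\mathfrak d^{-1})^4$ be its dual. For a symmetric
$4\times4$ matrix $A$ over $k_\infty$ put
\[
\cN_H(A)=\#\{(h,\xi)\in\Lambda_y\times\Lambda_y^*\mid
|h|\le H,\ |Ah-\xi|\le1/H\}.
\]

\begin{lem}\label{lem:weyl}
Let $\varpi$ range over a bounded set in $C_c^\infty(k_\infty^4)$. Uniformly in
$x^0$ and $\beta$,
\[
\sum_{x\in x^0+\Lambda_y}\varpi(x/H)\,
e\bigl(\tfrac12\langle Ax,x\rangle+\langle\beta,x\rangle\bigr)
\ll H^{2n}\,\cN_H(A)^{1/2}.
\]
\end{lem}

\begin{proof}
Square the sum, write the two variables as $x+h$ and $x$, and apply Poisson
summation in $x$. Since $\Lambda_y$ has fixed covolume, the square is
\[
\ll H^{4n}\sum_{h\in\Lambda_y,\ |h|\ll H}\ \sum_{\xi\in\Lambda_y^*}
(1+H|Ah-\xi|)^{-4n-1}\ll H^{4n}\,\cN_H(A).\qedhere
\]
\end{proof}

Applied directly, Lemma \ref{lem:descent} would lose a factor $y^{4n}$ in the
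cusp. A second application, with $d=2$, reduces the loss to $y^{2n}$, which the
measure of the cusp absorbs.

\begin{prop}\label{prop:cusp}
Let $A$ be symmetric, with $A$ and $A^{-1}$ bounded. Suppose that the determinant
$D$ of its block $A'$ with indices $2,3$ is invertible. If
$1\le y\le\min(H,\tau H)$, then
\[
\int_\cD\cN_H(\tau\sigma A)^{1/2}d\sigma\ll H^\eps y^{2n}|D|_\infty^{-1/2}.
\]
\end{prop}

\begin{proof}
Suppose first that $\tau<1$. The pairs counted satisfy $|\xi|\ll\tau H$ and
$|(\tau\sigma)^{-1}A^{-1}\xi-h|\ll(\tau H)^{-1}$. So we may interchange $h$ and
$\xi$, reverse the order of the coordinates, and replace $(A,\sigma,\tau,H)$ by
$(A^{-1},\sigma^{-1},\tau^{-1},\tau H)$. This replaces $D$ by $D/\det A$. Hence we
may assume $\tau\ge1$.

By Lemma \ref{lem:descent} with $d=4$ we may replace $H$ by $y$, at a cost
$H^\eps$. In $\cN_y(\tau\sigma A)$ there are $O(1)$ choices of $(h_0,h_1)$. Once
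$h$ is known, there are $O(y^{2n})$ choices of $(\xi_0,\xi_1)$. Therefore
\[
\cN_y(\tau\sigma A)\ll y^{2n}\,n_y(\tau\sigma),
\]
where $n_r$ is formed with the matrix $A'$ and the lattices
$y^{-1}\gm\times y^{-3}\gm$ and
$y\gm^{-1}\mathfrak d^{-1}\times y^3\gm^{-1}\mathfrak d^{-1}$.

Put $r_0=\max(y/\tau,1/y)$, so that $\tau^{-1/2}\le r_0\le y$. Consider the pairs
$(h,\xi)$ counted by $n_{r_0}(\tau\sigma)$.
\begin{itemize}
\item If $\tau\ge y^2$, then $|A'h|\le1/y$, and each $h$ has $O(1)$ partners $\xi$.
\item If $\tau\le y^2$, then $|\xi|\ll y$, which leaves $O(1)$ choices of $\xi$.
Each of them confines $A'h$ to a ball of radius $O(1/y)$.
\end{itemize}
In both cases $h$ lies in a union of $O(|D|_\infty^{-1})$ balls of radius $1/y$.
Hence $n_{r_0}(\tau\sigma)\ll y^{2n}|D|_\infty^{-1}$. Lemma \ref{lem:descent} with
$d=2$ gives
\[
\int_\cD\cN_y(\tau\sigma A)\,d\sigma\ll y^{4n+\eps}|D|_\infty^{-1},
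\]
and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{Lattice sums}\label{sec:sums}

Let $X$ be large and $M=X^{1/(4n)}$. Let $\gq$ be a squarefree ideal prime to
$\Tf$, of norm $Q$. We write $\lesssim$ for $\ll(QX)^\eps$. Let
$\Phi_\gq=\prod_{v\nmid\infty}\Phi_v$, where $\Phi_v$ is
\begin{itemize}
\item the characteristic function of $G(\co_v)x_{L_v}$ for $v\in\Tf$;
\item the function $\nu_v$ for $v\mid\gq$;
\item the characteristic function of $V(\co_v)$ for the other $v$.
\end{itemize}
Each $\Phi_v$ is locally constant and $G(\co_v)$-invariant.

\begin{defn}
An \emph{atom of frequency $U$}, where $1\le U\le X$, is a function
\[
f(x)=w(x/M)\,\psi\bigl(UF(x/M)\bigr),\qquad F(z)=\log|P(z)|_\infty-c .
\]
Here $c=O(1)$ is real, $w$ lies in a bounded subset of
$C_c^\infty(V^{\rm ss}(k_\infty))$, and $\widehat\psi$ lies in a bounded set of
smooth functions supported in $1/2\le|t|\le2$. For $U=1$ we also allow $\psi=1$.
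\end{defn}

For $\Phi=f\otimes\Phi_\gq$ and $g\in G(\A)^1$ we put
\[
\Theta(g)=\sum_{x\in V(k),\ x_0\ne0}\Phi(gx),\qquad
\Theta^0(g)=\Delta_k^{-3/2}\sum_{x_0\in k^\times}\int_{\A^3}\Phi(g(x_0,x'))\,dx'.
\]
Both are right $B(k)$-invariant. This section is devoted to the following estimate.

\begin{prop}\label{prop:lattice}
Let $f$ be an atom of frequency $U$, let $Q\le X$, and let
$g\in\mathfrak S\,a(y)$ with $y\ge1$. Then $\Theta(g)=\Theta^0(g)=0$ unless
$y^3\ll M$, and the following hold.
\begin{enumerate}[\rm(1)]
\item If $U\le M^3$, then
\[
y^{-2n}(\Theta(g)-\Theta^0(g))\lesssim X^{3/4}+QX^{1/2}U^{(2n-1)/3}.
\]
\item If $M^{\ell-1}\le U\le M^\ell$ for an integer $\ell\ge3$, and
$m=\max(7,\ell+2)$, then
\[
y^{-2n}(\Theta(g)-\Theta^0(g))\lesssim QX^{1-1/(4m(m+1))}.
\]
\item If $y=1$, then $\Theta^0(g)=\Delta_k^{-2}\int_{V(\A)}\Phi+O(X^{3/4+\eps})$.
\end{enumerate}
\end{prop}

Write $g=\gamma a(y)$ with $\gamma\in\mathfrak S$. We absorb $\gamma_\infty$ into
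the atom $f$. The finite part of $\gamma$ lies in finitely many cosets of
$G(\widehat\co)$. So there is a fixed positive integer $N_0\in\mathfrak d$ such that
\[
\Phi(gx)=f(a(y)x)\,\varphi(x)\prod_{v\mid\gq,\ v\nmid N_0}\nu_v(x)
\qquad(x\in V(k)),
\]
where $\varphi$ is bounded, supported in $\gm^4$ with $\gm=N_0^{-1}\co$, and
periodic modulo $N_0\co^4$. We may thus assume that $\gq$ is prime to $N_0$.
A nonzero term has $|x_i|\ll My^{2i-3}$. This proves the first assertion, and
from now on $y^3\ll M$.

We record a simple bound before continuing.

\begin{lem}\label{lem:reducible}
Let $f$ be any bounded function supported in $|x|\ll M$, and let $\gq$ be
arbitrary. Then $\sum_{x_0\ne0}|\Phi(gx)|\lesssim X$. The forms reducible over $k$
contribute $\lesssim X^{3/4}$ to this sum.
\end{lem}

\begin{proof}
We have $\prod_{v\mid\gq}\nu_v(x)\lesssim\sum N\gr$, summed over the $\gr\mid\gq$
with $x\in(\gr\gm)^4$. For each $\gr$ there are $O((M/y^3)^n/N\gr)$ choices of
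$x_0\ne0$. For $i\ge1$ there are $O((My^{2i-3})^n)$ choices of $x_i$. This gives
the first bound, and also the second for forms with $x_3=0$.

Suppose $x_3\ne0$ and $x(\rho,1)=0$ with $\rho\in k$. Then $N_0x_0\rho$ is an
integer of $k$ which divides $N_0^3x_0^2x_3$ and whose conjugates are $X^{O(1)}$.
So $x_0,x_1,x_3$ leave $O(X^\eps)$ choices of $\rho$, and $\rho$ determines $x_2$.
\end{proof}

Let $\Sigma$ and $\Sigma^0$ be defined like $\Theta(g)$ and $\Theta^0(g)$, but
with $x_0=0$ included.

\begin{lem}\label{lem:xzero}
The terms with $x_0=0$ contribute
$\lesssim Q\min(X^{1/2}U^{n/2},\,X^{5/6}y^{2n})$ to $\Sigma-\Sigma^0$.
\end{lem}

\begin{proof}
The trivial bound is $\lesssim QX^{3/4}y^{3n}\ll QX^{5/6}y^{2n}$.

For the other bound, note that $P=x_1^2(x_2^2-4x_1x_3)$ when $x_0=0$. For each of
the $O(X^{1/2})$ pairs $(x_1,x_2)$ we apply Poisson summation in $x_3$. The mean of
$\nu_v(0,x_1,x_2,\cdot)$ is $2$, so the Fourier coefficients are $\lesssim1$. As a
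function of $z_3$, the phase $F$ is a translate of $\log|z_3|_\infty$ plus a
constant, and its Hessian is nondegenerate. So each integral is
$\ll(My^3)^nU^{-n/2}$. There are $\lesssim Q(U/(My^3))^n$ nonzero frequencies for
which it is not negligible. These contribute $\lesssim QX^{1/2}U^{n/2}$ in all.

At the zero frequency, the coefficient depends on $(x_1,x_2)$ only modulo $N_0$.
The integral is $(My^3)^n$ times a function of $(yx_1/M,\ x_2/(yM))$ with bounded
derivatives, as one sees by taking $F$ as a coordinate. Since $M/y\gg M^{2/3}$,
the sum over $(x_1,x_2)$ differs negligibly from the corresponding term of $\Sigma^0$.
\end{proof}

As $n\ge2$, we have $n/2\le(2n-1)/3$. It therefore suffices to prove (1) and (2)
for $\Sigma-\Sigma^0$.

\subsection{Poisson summation}\label{ss:poisson}
We have
\[
\Sigma=\sum_{\xi\in(N_0^2\gq)^{-1}\co^4}c(\xi)\,\widehat f(a(y)^{-1}\xi),\qquad
c(\xi)\ll\prod_{v\mid\gq}\widehat\nu_v(\xi),
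\]
and $\Sigma^0$ is the part with $\xi_1=\xi_2=\xi_3=0$. Call $\sum|c(\xi)|$, taken
over a set of $\xi$, the \emph{mass} of that set. By Lemma \ref{lem:nu}, any unit
ball has mass $\lesssim Q$.

Put $Z=U/M$. Integration by parts shows that the terms with
$|a(y)^{-1}\xi|>X^\eps Z$ are negligible. For all $\xi$ we have
\begin{equation}\label{eq:fhat}
\widehat f(\xi)\ll XU^{-2n-1/2}=X^{1/2}Z^{-2n}U^{-1/2}.
\end{equation}
To see this, write $\psi(UF)=\int\widehat\psi(t)e(tUF)\,dt$ and apply stationary
phase in the $4n+1$ variables $(t,z)$. The Hessian of $tF(z)$ is $tA(z)$ bordered
by $\nabla F$. It is nondegenerate, because $A(z)z=-\nabla F$ and
$\langle\nabla F,z\rangle=4n$.

Thus, up to factors $X^\eps$, the coordinate $\xi_i$ ranges over a ball of volume
\[
B_i=(Zy^{3-2i})^n .
\]
The nonzero vectors $(\xi_0,0,0,0)$ have mass $\lesssim B_0$. For $y=1$ they
contribute $\lesssim X^{1/2}Z^{-n}\le X^{3/4}$. The term $x_0=0$ of $\Sigma^0$ is
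then also $\lesssim X^{3/4}$, and (3) follows. We see in the same way that
\begin{equation}\label{eq:sigma0}
\Sigma^0\lesssim X^{1/2}Z^{-2n}(1+B_0)\ll X^{1/2}y^{2n}\qquad(U\ge M^{3/2}).
\end{equation}

\smallskip
\emph{The case $U\le M$.} Here $B_3\le B_2\le\min(1,B_1)$. By Lemma \ref{lem:nu},
the denominator of $\xi$ at the primes of $\gq$ is a product $\gr_0\gr_1\gr_3$. At
the primes of $\gr_1$ all four coordinates have a pole. At those of $\gr_0$ or
$\gr_3$, only $\xi_0$ or $\xi_3$, respectively, has one. Moreover
$c(\xi)\lesssim N(\gr_0\gr_1\gr_3)^{-1}$. Fix the three ideals.

If $\gr_1\ne\co$, then $\xi_1,\xi_2$ are nonzero elements of $N_0^{-2}\gr_1^{-1}$.
They determine $\xi_i$ modulo $N_0^{-2}\gr_i^{-1}$ for $i=0,3$. The mass of these
$\xi$ is
\[
\lesssim N\gr_1\,B_1B_2(1+B_0)(1+B_3)\ll QZ^{2n}(1+B_0).
\]
If $\gr_1=\co$, the $\xi$ with $(\xi_1,\xi_2,\xi_3)\ne0$ have mass
$\lesssim(1+B_0)B_1$. By \eqref{eq:fhat},
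\[
y^{-2n}(\Sigma-\Sigma^0)\lesssim
X^{1/2}\bigl(Q+Q(Zy)^n+(Zy)^{-n}+y^{2n}\bigr).
\]
Since $M^{-1}\le Zy\ll U^{1/3}$ and $y^{2n}\ll X^{1/6}$, this gives (1).

\smallskip
\emph{The case $M\le U\le M^2$ and $y\ge U^{2/3}/M$.} The total mass is
$\lesssim Q\prod_i(1+B_i)$, and $B_0\ge B_1\ge1$. Hence
\[
y^{-2n}(\Sigma-\Sigma^0)\lesssim QX^{1/2}U^{-1/2}\,(y^2+Zy+Z^2/y^2)^n .
\]
Each term in the bracket is $O(U^{2/3})$, and (1) follows.

\subsection{The Weyl estimate}
In all remaining cases $U\ge M^{3/2}$, so by \eqref{eq:sigma0} it is enough to
bound $\Sigma$. Expanding the periodic weight on $\gm^4$ into characters, we get
\[
\Sigma\lesssim Q\sup_\beta|S|,\qquad
S=\sum_{x\in\Lambda_y}f(x)\,e(\langle\beta,x\rangle).
\]
Put $H=MU^{-1/3}$ and $\tau=U/M^2$. To finish (1) we must show that
\begin{equation}\label{eq:S}
S\lesssim y^{2n}XH^{-2n}U^{-1/3}=y^{2n}X^{1/2}U^{(2n-1)/3}
\end{equation}
in the following two cases.

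\smallskip
\emph{The case $M^2\le U\le M^3$ and $y\ge H$.} The points with
$|F(x/M)|>U^{-1/3}$ contribute negligibly. There are $O(M^{2n}y^{-4n})$ pairs
$(x_0,x_1)$. For each, the remaining $(x_2,x_3)$ lie in $O(M^{2n}U^{-1/3})$ unit
balls, by Lemma \ref{lem:hess} (2) and $U^{-1/3}\ge M^{-1}$. Each ball contains
$O(y^{4n})$ lattice points. So $S\ll XU^{-1/3}$, which gives \eqref{eq:S}.

\smallskip
\emph{The case $y\le\min(H,\tau H)$.} Take $\varpi\in C_c^\infty(k_\infty^4)$ with
integral $1$, and insert
\[
1=XH^{-4n}\int\varpi\bigl((x-Mz)/H\bigr)\,dz
\]
into $S$. Up to a negligible error, $z$ is confined to a fixed compact subset of
$V^{\rm ss}(k_\infty)$ and satisfies $F(z)\ll U^{-1/3}$. Next write
$\psi(UF)=\int\widehat\psi(t)e(tUF)\,dt$. For $x=Mz+h$, the phase $tUF(x/M)$ is the
sum of an affine function of $h$, the form $\frac12t\tau\langle A(z)h,h\rangle$, and
a remainder. Since $U(H/M)^3=1$, the remainder is a function of $h/H$ with bounded
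derivatives. By Lemma \ref{lem:weyl},
\[
S\ll XH^{-2n}\int_{1/2\le|t|\le2}\int_{F(z)\ll U^{-1/3}}
\cN_H(t\tau A(z))^{1/2}\,dz\,dt .
\]

Replace $z$ by $\rho z$, and average over $\rho$ in a compact neighbourhood of $1$
in the group $|\rho|_\infty=1$. This preserves $F$ and $dz$, and only enlarges the
compact set. By \eqref{eq:hom} it replaces $tA(z)$ by $\sigma A(z)$, where
$\sigma=t\rho^{-2}$. The map $(t,\rho)\mapsto\sigma$ is a local diffeomorphism to
$k_\infty^\times$, with image in $\cD$ for suitable $C$. So Proposition
\ref{prop:cusp} gives
\[
S\lesssim y^{2n}XH^{-2n}\int_{F(z)\ll U^{-1/3}}|D(z)|_\infty^{-1/2}\,dz .
\]
By Lemma \ref{lem:hess} (3) and the homogeneity of $D$, the integral is
$O(U^{-1/3})$. This proves \eqref{eq:S} and completes (1).

\subsection{Large frequencies}
We prove (2). Put $s=m(m+1)/2$ and
\[
\mathcal G_0(\alpha)=\sum_{u\in\co,\ |u|\le H}e\Bigl(\tr\sum_{j=1}^m\alpha_ju^j\Bigr),
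\qquad \alpha\in(k_\infty/\mathfrak d^{-1})^m .
\]
Vinogradov's mean value theorem for number fields \cite[Section 15]{Wo} states that
\begin{equation}\label{eq:vmvt}
\int|\mathcal G_0(\alpha)|^{2s}d\alpha\ll H^{ns+\eps}.
\end{equation}
We now take $H=(M^{\ell+2}/U)^{1/(\ell+1)}$. Then
$M^{2/(\ell+1)}\le H\le M^{3/4}$. Also $U(H/M)^{m+1}\le1$, because
$m+1\ge(\ell^2-1)/(\ell-2)$.

Choose $\mathbf e=(0,0,0,\lambda)\in\Lambda_y$ with $\lambda\in[1,2]$. The support of
$f$ meets $O(X/M^n)$ cosets of $\co\mathbf e$ in $\Lambda_y$. Fix one coset, and
fix $t$ with $1/2\le|t|\le2$. It suffices to show that the sum $S'$ over this coset of
\[
f_t(x)=w(x/M)\,e\bigl(tUF(x/M)+\langle\beta,x\rangle\bigr)
\]
is $\lesssim M^{n-n/(2s)}$. We have
\[
S'\ll H^{-n}\sum_x|S'(x)|,\qquad
S'(x)=\sum_{u\in\co,\ |u|\le H}f_t(x+u\mathbf e),
\]
where $x$ runs over $O(M^n)$ points of the coset.

At each place write $P(z+(0,0,0,u))/P(z)=(1-\rho_1u)(1-\rho_2u)$ with
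$\rho_1,\rho_2\in\C$, and put $p_j(z)=\rho_1^j+\rho_2^j$. We have
$(\rho_1,\rho_2)\ne(0,0)$, since $x_0$ and $\partial_3P$ have no common zero on
$V^{\rm ss}$. Hence two consecutive $p_j$ never vanish together. Also
$\partial_3p_j=jp_{j+1}$. The Taylor coefficients in $u$ of the phase are
\[
\alpha_j(x)=-tU\lambda^jM^{-j}p_j(x/M)/j,
\]
apart from a constant added to $\alpha_1$.

Let $\mathcal B(x)$ be the box $|\alpha_j-\alpha_j(x)|\le H^{-j}$ $(1\le j\le m)$ in
the torus. Its volume is $\asymp H^{-ns}$. For $\alpha\in\mathcal B(x)$, the terms of
$S'(x)$ are those of $\mathcal G_0(\alpha)$ times a function of $u/H$ with bounded
derivatives. Fourier inversion gives
\[
S'(x)\ll\mathcal G(\alpha):=\int_{k_\infty}
\frac{|\mathcal G_0(\alpha_1+\xi/H,\alpha_2,\dots,\alpha_m)|}{(1+|\xi|)^{n+1}}\,d\xi .
\]
By Minkowski's inequality, $\mathcal G$ also satisfies \eqref{eq:vmvt}.

The boxes have bounded overlap. To check this we may restrict to points $x$ and
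$x'=x+u\mathbf e$ with $|u|\le c_0M$, where $c_0$ is a small constant. For
$j\in\{\ell,\ell+1\}$ the difference $\alpha_j(x')-\alpha_j(x)$ is $O(c_0)$. If the
boxes meet, it is therefore at most $2H^{-j}$ in $k_\infty$ itself. At each place
$v$, for one of these two $j$, its component is $\gg UM^{-j-1}|u_v|$. Hence
$|u_v|\ll M^{j+1}/(UH^j)\le1$, which leaves $O(1)$ choices of $u$.

It follows that
\[
\sum_x|S'(x)|^{2s}\ll H^{ns}\int\mathcal G^{2s}\lesssim H^{2ns}.
\]
H\"older's inequality gives $S'\lesssim M^{n-n/(2s)}$. Hence
$S\lesssim X^{1-1/(4m(m+1))}$, and Proposition \ref{prop:lattice} is proved.

\section{Zeta integrals and the main terms}\label{sec:zeta}

Let $\sC^\circ$ be the set of $R\in\sC(L_T)$ which are maximal at every $v\in\Tf$.
For a character $\omega$ of $\cl(k)$ and a function $W$ on $\R_{>0}$ put
\[
S_\gq(W,\omega)=\sum_{R\in\sC^\circ}\frac{\omega(\st(R))}{\#\aut(R)}\,
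W(N(\Delta_R))\prod_{v\mid\gq}\nu_v(R),
\]
and let
\begin{align*}
\mathcal M_\gq(W,\omega)={}&\delta(\omega)\,\gA_0\,\widetilde W(1)
 \prod_{v\mid\gq}(1+q_v^{-1})\\
&+\delta(\omega^3)\,\gB_0(\omega)\,\widetilde W(5/6)\prod_{v\mid\gq}(1+\eta_v).
\end{align*}

Fix a smooth function $w_0\ge0$ on $\prod_{v\mid\infty}V_{L_v}$ which is invariant
under $\mathcal K_\infty$ and $\R_{>0}$ and has compact support modulo $\R_{>0}$.
Normalize it by $\int_{G(k_\infty)^1}w_0(gx)\,d^1g=1$. Let $W$ be smooth, bounded and
supported in $u\asymp X$, and put
\[
\Phi_\infty(x)=w_0(x)W(|P(x)|_\infty),\qquad\Phi=\Phi_\infty\otimes\Phi_\gq .
\]
Unfolding as in \cite[Section 4]{Ta2} gives
\begin{equation}\label{eq:unfold}
S_\gq(W,\omega)=\int_{G(\A)^1/G(k)}\omega(\det g)
\sum_{x\in V(k)\ \text{irreducible}}\Phi(gx)\,d^1g .
\end{equation}
Irreducible forms have $x_0\ne0$. So Lemma \ref{lem:reducible} shows that, for all $\gq$,
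\begin{equation}\label{eq:trivial}
S_\gq(W,\omega)\lesssim X .
\end{equation}

\begin{prop}\label{prop:mainterm}
Let $Q\le X$. Suppose that $\Phi_\infty$ is a sum of $O(\log X)$ atoms and a
negligible function supported in $|x|\ll M$. Suppose also that each atom satisfies
$y^{-2n}(\Theta(g)-\Theta^0(g))\lesssim\mathcal R$ for $g\in\mathfrak S\,a(y)$,
$y\ge1$. Then
\[
S_\gq(W,\omega)-\mathcal M_\gq(W,\omega)\lesssim X^{3/4}+\mathcal R .
\]
\end{prop}

\begin{proof}
Insert $1=(1-\chi^*)+\chi^*$ in \eqref{eq:unfold}, and unfold the second part to
$G(\A)^1/B(k)$. By Lemma \ref{lem:reducible} and the hypothesis, we may replace the
inner sum by $\Theta^0(g)$, with a total error $\lesssim X^{3/4}+\mathcal R$.

By Proposition \ref{prop:lattice} (3), the first part is then
\[
\Delta_k^{-2}\int_{V(\A)}\Phi\cdot\int(1-\chi^*)\,\omega(\det g)\,d^1g+O(X^{3/4+\eps}).
\]
The last integral is a constant, and it vanishes if $\omega\ne1$. Indeed
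$\omega(\det g)$ has mean zero both on $G(\A)^1/G(k)$ and on each level set of
$\hgt$ in $G(\A)^1/B(k)$.

For the second part put $\phi(b)=\int_{\A^3}\Phi(b,x')\,dx'$. In Iwasawa coordinates,
with $t=t_1$ and $z=t_1t_2\in\A^1$, we have
\[
\Theta^0(g)=\Delta_k^{-3/2}|t|_\A^3\sum_{a\in k^\times}\phi(t^3z^{-1}a).
\]
Integrate over $\kappa$ and $u$, and substitute $b=t^3z^{-1}a$. Since
$\omega(z)=\omega(t)^3\bar\omega(b)$, the second part equals
\begin{equation}\label{eq:cusp}
\frac{\delta(\omega^3)\,\gc_k}{3\Delta_k^{1/2}}\int_{\A^\times}
\bar\omega(b)\,|b|_\A^{1/3}\chi(|b|_\A^{1/3})\,\phi(b)\,d^\times b .
\end{equation}
By Mellin inversion the integral is
\[
\frac1{2\pi i}\int_{\operatorname{Re}s=2}\frac{\widetilde\chi(s)}{s-1/3}\,\mathcal T(s)\,ds,
\qquad \mathcal T(s)=\int_{\A^\times}\bar\omega(b)|b|_\A^s\phi(b)\,d^\times b .
\]
Here $\widetilde\chi(s)=\int_0^\infty u^{1/3-s}\,d\chi(u^{1/3})$ is entire and rapidly
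decreasing in vertical strips, and $\widetilde\chi(1/3)=1$.

The integral of $\nu_v$ over $x_1,x_2,x_3$ is the sum of the characteristic functions
of $\co_v$ and $\gp_v$. Hence
\[
\mathcal T(s)=L(s,\bar\omega)\int|x_0|_\infty^{s-1}\Phi_\infty(x)\,dx\,
\prod_{v\in\Tf}b_v(s)\prod_{v\mid\gq}(1+\bar\omega(\gp_v)q_v^{-s}),
\]
where
\[
b_v(s)=\frac{1-\bar\omega(\gp_v)q_v^{-s}}{1-q_v^{-1}}
\int_{G(\co_v)x_{L_v}}\bar\omega(x_0)|x_0|_v^{s-1}dx .
\]
For $\operatorname{Re}s\ge\eps$ the archimedean factor is holomorphic and
$O(X^{(3+\operatorname{Re}s)/4})$. We move the contour to $\operatorname{Re}s=\eps$,
where the integral is $\lesssim X^{3/4}$. We pass the pole at $s=1/3$, and for
$\omega=1$ also the pole at $s=1$. The residue at the latter is a constant multiple
of $\int_{V(\A)}\Phi$. It remains to evaluate the two resulting terms.

The orbit $G(\co_v)x_{L_v}$ has volume $\alpha_v$ \cite[Proposition 5.1]{DW1}. So the
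multiples of $\int\Phi$ add up to
\[
c_1\,\delta(\omega)\,\widetilde W(1)\prod_{v\in\Tf}\alpha_v\prod_{v\mid\gq}(1+q_v^{-1}),
\]
where $c_1$ depends only on $k$ and $(L_v)_{v\mid\infty}$. Take $\Tf=\emptyset$,
$\gq=\co$ and a fixed smooth weight. Then $\mathcal R=X^{3/4}$ is admissible, and
comparison with the known main term \cite{Ta1,Ta2} gives
$c_1=\frac12\gc_k\zeta_k(2)\prod_{v\mid\infty}\alpha_v$.

For the term at $s=1/3$, the archimedean local theory of Shintani and
Datskovsky--Wright, as recorded in \cite[Proposition 5.6]{Ta2}, gives
\[
\int|x_0|_\infty^{-2/3}\Phi_\infty\,dx
=\prod_{v\mid\infty}\beta_v\int_{G(k_\infty)}|P(gx)|_\infty^{5/6}\Phi_\infty(gx)\,dg
=\frac{\widetilde W(5/6)}2\prod_{v\mid\infty}\beta_v .
\]
Now let $v\in\Tf$, and write $q=q_v$ and $\eta=\eta_v$, so that $\eta^3=q^{-1}$. The
mean of $\bar\omega(x_0)|x_0|_v^{-2/3}$ over the orbit is the mean of
$(q\eta)^{\operatorname{ord}x_{L_v}(r)}$ over $r\in\mathbb P^1(\co_v)$. On a residue
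class of $\mathbb P^1$ this mean is
\begin{itemize}
\item $1$, if the class is not a zero of $x_{L_v}$;
\item $(q-1)\eta/(1-\eta)=q(\eta+\eta^2+\eta^3)$, if it is a simple zero;
\item $q\eta$, if it is a multiple zero.
\end{itemize}
With $j_1$ simple and $j_2$ multiple zeros, the overall mean is
\[
\frac q{q+1}\bigl(1+\eta^3+j_1(\eta+\eta^2)+j_2(\eta-\eta^3)\bigr)=\frac q{q+1}E_v(\eta),
\]
as one checks for the five splitting types. Hence $b_v(1/3)=\beta_v$. Inserting these
values in \eqref{eq:cusp} gives the second term of $\mathcal M_\gq(W,\omega)$.
\end{proof}

\section{Density theorems}\label{sec:density}

We first estimate $S_\gq$, with enough uniformity in $\gq$ for the sieve.

\begin{prop}\label{prop:uniform}
Let $X\ge1$, and let $\gq$ be any squarefree ideal prime to $\Tf$.
\begin{enumerate}[\rm(1)]
\item If $W(u)=W_1(u/X)$ with $W_1\in C_c^\infty(\R_{>0})$ fixed, then
\[
S_\gq(W,\omega)-\mathcal M_\gq(W,\omega)\lesssim Q^{1/2}X^{3/4}.
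\]
\item If $W$ is the characteristic function of $(0,X)$, then
\[
S_\gq(W,\omega)-\mathcal M_\gq(W,\omega)\lesssim Q^{1/2}X^{1-\delta_n}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $Q>X^{1/2}$ this follows from \eqref{eq:trivial}. Otherwise we note that
$\Phi_\infty$ is an atom of frequency $1$. Propositions \ref{prop:lattice} (1) and
\ref{prop:mainterm} give the error $X^{3/4}+QX^{1/2}\ll Q^{1/2}X^{3/4}$.

(2) Write $\delta=\delta_n$, and note that $\delta\le1/4$. By dyadic summation we may
replace $(0,X)$ by $[X/2,X)$. Put $U_0=X^\delta Q^{-1/2}$. If $U_0<10$, then
\eqref{eq:trivial} suffices, so assume $U_0\ge10$.

Fix a smooth $\varrho\ge0$ supported in $[-1,1]$ with integral $1$. Let
$W^\pm(u)=\phi^\pm(\log(u/X))$, where $\phi^\pm$ is the convolution of
$U_0\varrho(U_0\,\cdot)$ with the characteristic function of
\[
[c_1,c_2]=[-\log2\mp U_0^{-1},\ \pm U_0^{-1}].
\]
Then $W^-\le W\le W^+$, and hence
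\[
|S_\gq(W-W^-,\omega)|\le S_\gq(W^+,1)-S_\gq(W^-,1).
\]
The main terms for $W$ and $W^\pm$ differ by $\lesssim X/U_0=Q^{1/2}X^{1-\delta}$. So
it is enough to prove the estimate for $W^\pm$.

We have
\[
\widehat{\phi^\pm}(t)=\frac{e(-c_1t)-e(-c_2t)}{2\pi it}\,\widehat\varrho(t/U_0).
\]
Apply a smooth dyadic partition of unity in $t$. The part with $t\ll1$ gives a
function with bounded derivatives. The part with $|t|\asymp U$ gives two functions
$\psi(U(\,\cdot\,-c_i))$, with $\psi$ as in the definition of an atom. The parts with
$U>U_0X^\eps$ are negligible. Multiply by $w_0$ and by a fixed cutoff equal to $1$ on
the support of $\phi^\pm$. This decomposes $\Phi_\infty$ as required in Proposition
\ref{prop:mainterm}, into atoms of frequency $U\le U_0X^\eps$.

Suppose that $\delta=3/(4n+4)$. Then $U\le M^3$ for small $\eps$. As $n\ge2$,
Proposition \ref{prop:lattice} (1) allows
\[
\mathcal R=X^{3/4}+QX^{1/2}U_0^{(2n-1)/3}
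\ll Q^{1/2}X^{1/2+(2n-1)\delta/3}=Q^{1/2}X^{1-\delta}.
\]

Otherwise $\delta=n^{-2/3}/10$ and $n>7^3$. For $U\le M^2$, Proposition
\ref{prop:lattice} (1) gives the bound $QX^{5/6}\le QX^{1-2\delta}$. For $U>M^2$ we use
Proposition \ref{prop:lattice} (2) with $\ell\le4n\delta+2$. Then
\[
m\le\max(7,\tfrac25n^{1/3}+4)\le n^{1/3},\qquad
4m(m+1)\le5n^{2/3}=\frac1{2\delta}.
\]
So we may take $\mathcal R=QX^{1-2\delta}$. This is at most $Q^{1/2}X^{1-\delta}$,
because $U_0\ge1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:const} and \ref{thm:smooth}]
A nontrivial automorphism occurs only for orders in cyclic cubic extensions. There are
$O(X^{1/2+\eps})$ of these with $N(\Delta_R)\ll X$; see the proof of
\cite[Theorem 6.6]{Ta2}. We may therefore count with the weights $1/\#\aut(R)$. By
orthogonality it suffices to estimate the counts twisted by $\omega(\st(R))$.

Let $W$ be either weight of Proposition \ref{prop:uniform}, and let $\delta$ be $1/4$
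or $\delta_n$ accordingly. For an ideal $\gn$ put $W_\gn(u)=W(N(\gn)^2u)$. The orders
of a cubic extension can be specified place by place. Passing to a suborder of index
$\gn$ multiplies the Steinitz class by $\gn$ and the norm of the discriminant by
$N(\gn)^2$. So we may apply Lemma \ref{lem:sieve} with $u=\omega(\gp_v)q_v^{-2s}$.

For maximal orders we use the second identity of that lemma at every $v\notin T$. The
twisted count becomes
\[
\sum_{\gq_1,\gq_2,\gq_3}\mu(\gq_1\gq_3)\,\omega(\gn)\,S_{\gq_1\gq_2}(W_\gn,\omega),
\qquad\gn=\gq_1\gq_2^2\gq_3^2,
\]
where $\gq_1\gq_2\gq_3$ is squarefree and prime to $\Tf$. Only ideals with
$N(\gn)\ll X^{1/2}$ contribute. Since $\delta\le1/4$, the errors of Proposition
\ref{prop:uniform} add up to
\[
\ll X^{1-\delta+\eps}\sum_{N(\gn)\ll X^{1/2}}N(\gn)^{1/2-2(1-\delta)}
\ll X^{1-\delta+2\eps}.
\]
Extending the main terms to all $\gn$ costs $O(X^{1/2+\eps})$. The resulting Euler
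factor at $v\notin T$ is
\[
1-u^2-(u-u^2)(1+\lambda)=(1-u)(1-\lambda u).
\]
Here $(u,\lambda)=(q_v^{-2},q_v^{-1})$ for the first term, and
$(u,\lambda)=(\eta_v^5,\eta_v)$ for the second. As $\eta_v^6=q_v^{-2}$, we obtain
$\gA_{L_T}^{\max}$ and $\gB_{L_T}^{\max}(\ga)$.

For all orders we use the first identity of Lemma \ref{lem:sieve} at $v\in\Tf$. The
twisted count is $\sum_\gn c_\gn S_\co(W_\gn,\omega)$, where
\[
\sum_\gn c_\gn N(\gn)^{-2s}=\prod_{v\in\Tf}\Omega_v(\omega(\gp_v)q_v^{-2s}).
\]
This series converges absolutely for $\operatorname{Re}s>1/6$. The error is therefore
again $O(X^{1-\delta+\eps})$, and the two main terms are multiplied by the values of
the series at $s=1$ and $s=5/6$. This gives $\gA_{L_T}$ and $\gB_{L_T}(\ga)$.
\end{proof}

\end{document}
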